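\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\En}{\mathsf E}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cas}{\operatorname{cas}}
\newcommand{\Law}{\operatorname{Law}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Frontiers of non-Gaussian Fourier--Wiener series]{Absolute continuity for frontiers and level sets of non-Gaussian Fourier--Wiener series}
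\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Replacing the Gaussian coefficients in the Fourier series of planar Brownian motion by other i.i.d.\ variables produces a curve whose law is singular to the Gaussian one. We prove that the law of its outer boundary is nevertheless absolutely continuous with respect to that of the Gaussian outer boundary, provided the coefficients have all moments and their first and third moments vanish. The same holds for the level sets of its real part. In particular, up to absolute continuity, the Steinhaus series is bounded by an $\mathrm{SLE}_{8/3}$ loop, and half of the limiting Kloosterman path of Kowalski and Sawin is bounded by a Brownian frontier. The proof constructs a coupling that is exact at all times of a given exceptional type, whenever the Brownian exponent of that type corresponds to a dimension below $3/4$. On every fixed set of times of dimension above $3/4$, a nonzero fourth cumulant makes the laws singular.
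\end{abstract}

\maketitle

\section{Introduction}

We compare the geometry of non-Gaussian random Fourier series with that of Brownian motion. We first introduce the model and the main theorem, then recall the Brownian theory and the known non-Gaussian results, and finally describe the proof.

Write $e(t)=e^{2\pi it}$, fix $z_0\in\C$, and consider the \emph{Fourier--Wiener series}
\begin{equation}\label{eq:X}
X(t):=z_0t+\sum_{k\in\Z\setminus\{0\}}a_k\,\frac{e(kt)-1}{2\pi ik},\qquad t\in[0,1].
\end{equation}
Here the $a_k$ are i.i.d.\ copies of a real or complex random variable $a$ with
\begin{equation}\label{eq:conds}
\E a=0,\qquad \E|a|^2=1,\qquad \E a^3=\E a^2\bar a=0,\qquad \E|a|^p<\infty\ \text{ for all }p.
\end{equation}
Examples are random signs, uniform points of the unit circle (Steinhaus variables), and Sato--Tate variables.

Let $g_k$, $k\in\Z$, be i.i.d.\ centered Gaussians with the covariance of $a$, viewed as a vector of $\R^2$. Let $X^M$ be the series obtained from \eqref{eq:X} by using $g_k$ in place of $a_k$ for $|k|>M$. Set $B:=X^0$ and $X^\infty:=X$. If $\tau:=\E a^2$ vanishes, then $B$ is a planar Brownian bridge from $0$ to $z_0$.

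Fix a compact interval $J\subset[0,1]$ and a level $x_0\in\R$. For continuous $f:[0,1]\to\C$, let $O(f)$ be the unbounded component of $\C\setminus f(J)$. The \emph{frontier}, or outer boundary, of $f|_J$ is $\partial O(f)$. We treat two sets of times in parallel:
\begin{equation}\label{eq:T}
T(f):=\{t\in J: f(t)\in\partial O(f)\}\qquad\text{or}\qquad T(f):=\{t\in[0,1]:\Re f(t)=x_0\}.
\end{equation}
We call these the \emph{frontier case} and the \emph{level case}. In both, we record the times together with the positions, in the compact set
\[
\Phi(f):=\{(t,f(t)):t\in T(f)\}.
\]

The path $X$ determines all the $a_k$, so its law is singular to that of $B$ unless $a$ is Gaussian. One may then ask whether the two curves can still be told apart from their outlines, or from their level sets. Our main theorem shows that every almost sure property of these objects passes from $B$ to $X$.

\begin{theorem}\label{thm:main}
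Assume \eqref{eq:conds}. In both cases of \eqref{eq:T},
\[
\Law\Phi(X)\ll\Law\Phi(B).
\]
Moreover, there are $C,\ep>0$ such that, for every $M\ge1$, the series $X$ and $X^M$ can be coupled with $\P(\Phi(X)\ne\Phi(X^M))\le CM^{-\ep}$.
\end{theorem}

\begin{remark}[$\mathrm{SLE}_{8/3}$]
Take $\tau=0$, $z_0=0$ and $J=[0,1]$, so that $B$ is a Brownian loop of unit duration. The image of the Brownian loop measure under the outer boundary map is the $\mathrm{SLE}_{8/3}$ loop measure \cite{Wer08}. Hence the frontier of $X$, after an independent translation and dilation with a joint density, has a law that is absolutely continuous with respect to the $\mathrm{SLE}_{8/3}$ loop measure. This covers Steinhaus coefficients and the coefficients $(\pm1\pm i)/\sqrt2$. No scaling limit is taken.

The reverse absolute continuity fails in these examples. The first Fourier coefficient forces the diameter of $X$ to be at least $1/(2\pi)$, whereas a Brownian loop can be arbitrarily small.
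\end{remark}

\begin{remark}[Kloosterman paths]
Kowalski and Sawin \cite{KS16} showed that the polygonal paths of partial sums of normalized Kloosterman sums modulo $p$, with both parameters random, converge in law as $p\to\infty$. The limit $\mathrm K$ is \eqref{eq:X} with $z_0$ and the $a_k$ independent Sato--Tate variables. The Sato--Tate law has a density, so integrating Theorem~\ref{thm:main} over $z_0$ compares $\mathrm K$ with the Gaussian series in which $z_0=g_0$. On $[0,1/2]$ that series is a planar Brownian motion. Thus the law of the frontier of $\mathrm K[0,1/2]$ is absolutely continuous with respect to that of a Brownian frontier. The other half of $\mathrm K$ is a mirror image of the first.
\end{remark}

\begin{remark}[The dimension $3/4$]
The Brownian sets \eqref{eq:T} have dimensions $2/3$ and $1/2$. Theorem~\ref{thm:general} extends our coupling to exceptional times with any exponent corresponding to a dimension below $3/4$. Theorem~\ref{thm:sing} shows that, for all the coefficient laws named above, $X$ and $B$ are singular on every fixed compact subset of $[0,1/2]$ of dimension above $3/4$.
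\end{remark}

\subsection{Background on the Brownian frontier}
Mandelbrot conjectured that the Brownian frontier has dimension $4/3$. Lawler \cite{Law96} expressed this dimension through the two-path disconnection exponent, and Lawler, Schramm and Werner \cite{LSW02} proved that the exponent is $2/3$. The frontier was later identified with curves of $\mathrm{SLE}_{8/3}$ type \cite{LSW03,Wer08}. Brownian level sets are also understood in great detail; for instance, their exact Hausdorff gauge is known \cite{TW66}.

These theories rest on the Markov property and, for the frontier, on conformal invariance. Neither tool is available for $X$. The only part of the planar theory that our proof uses is the value of the disconnection exponent, stated in \eqref{eq:LSW}.

\subsection{Results on non-Gaussian Fourier series}
The classical theory of convergence and regularity is presented in \cite{Kah85}. Lai, Lau and Zhang \cite{LLZ26} recently computed dimensions of images and graphs for a class of Steinhaus series. Kowalski and Sawin \cite{KS17} determined the support of $\mathrm K$ and observed that the Gaussian series gives it probability zero. They suggested this as a possible reason for the distinctive look of Kloosterman paths. Kyselov \cite{Kys26} found a space-filling curve in that support.

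The closest Gaussian comparison results concern the rougher series with weights $k^{-1/2}$. Kim and Kriechbaum \cite{KK24} coupled its multiplicative chaos with a Gaussian chaos, in part of the subcritical range, so that the two random measures are equivalent. Basu Roy Chowdhury and Ganguly \cite{BG25} covered the whole subcritical range. Those couplings make summable errors along thick points. Theorem~\ref{thm:main} concerns the \emph{law} of a random set, and for it we need a coupling with no error at all at the relevant times. We know of no earlier absolute continuity theorem for the frontier or the level sets of a non-Gaussian Fourier series.

\subsection{Outline of the proof and organization}
We explore the curve on a sequence of finer and finer grids, discarding intervals that cannot meet $T(f)$. The record of this exploration depends continuously on $f$ and contains the values of $f$ on $T(f)$. The main estimate, Proposition~\ref{prop:block}, says that making one block of frequencies Gaussian barely changes the law of the record in total variation. Its proof has three parts.

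First, on a grid of $N$ points the exploration visits a set with gaps everywhere and with far fewer than $N^2$ additive quadruples. Second, the gaps let the Gaussian high frequencies imitate noise at low frequencies. As a result, the whole infinite record can be simulated by a decision tree that reads finitely many noisy observations. Third, the sensitivity of such a tree to the higher cumulants of $a$ is controlled by the number of additive quadruples that it reads. Summing over blocks gives the coupling. A Cameron--Martin shift inside one unvisited interval then deals with the finitely many remaining coefficients.

Several ingredients come from earlier work. Restricting the Gaussian comparison of a frequency block to a sparse set selected at coarser scales is a technique of \cite{KK24}. A scale-by-scale Lindeberg argument for exceptional points of random series appears in \cite{MS25}. The simulation is a comparison of experiments in the sense of \cite{Bla53}. Lemma~\ref{lem:tree} is a weighted Gaussian version of the Fourier growth bounds for decision trees \cite{Tal20,GTW21}, and we prove it by the iterated martingale method of \cite{GTW21}.

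Section~\ref{sec:explore} defines the exploration and proves Theorem~\ref{thm:main}, using two statements that are established in Section~\ref{sec:block}. Section~\ref{sec:general} contains the general coupling theorem, the singularity theorem and open questions. The appendix proves a Brownian estimate.

\subsection{Notation}
Constants $c,C$ may vary between lines. They may depend on the law of $a$ and on the fixed parameters, but not on scales or cutoffs. An event indexed by $N$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. We identify $[0,1)$ with $\T=\R/\Z$ and write $\pm A=A\cup(-A)$. By $W$ we denote a two-sided planar Brownian motion with $\E|W_t|^2=|t|$. Distances between paths are uniform distances, and
\[
f_{t,r}(s):=r^{-1/2}\big(f(t+rs)-f(t)\big),\qquad s\in[-1,1].
\]

\section{Exploration, coupling, and proof of Theorem \ref{thm:main}}\label{sec:explore}

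\subsection{Preliminaries}
Write $a_k=L\xi_k$ and $g_k=L\gamma_k$, where $L:\R^q\to\C$ is injective and linear, $q\in\{1,2\}$, and $\xi_k,\gamma_k$ have identity covariance. All third moments of $\xi_k$ vanish. Put $\cas=\cos+\sin$ and $\phi_k(t)=\cas(2\pi kt)/(2\pi k)$. For continuous $U:\T\to\R^q$, define
\[
\cX U(t):=z_0t+V(t)-V(0),\qquad V(t):=\tfrac{1-i}2\,LU(t)-\tfrac{1+i}2\,LU(-t).
\]
Then
\[
X^M=\cX\Big(\sum_{0<|k|\le M}\xi_k\phi_k+\sum_{|k|>M}\gamma_k\phi_k\Big).
\]
The value $\cX U(t)$ depends only on $U(t)$, $U(-t)$ and $U(0)$.

Let $\widetilde B(t)=B(t)+(g_0-z_0)t$. For real $h_1,h_2$ on $\T$, Parseval's identity gives
\begin{equation}\label{eq:cov}
\E\Big[\int h_1\,d\widetilde B\ \overline{\int h_2\,d\widetilde B}\Big]=\int h_1h_2,\qquad
\E\Big[\int h_1\,d\widetilde B\int h_2\,d\widetilde B\Big]=\tau\int h_1(t)h_2(-t)\,dt.
\end{equation}
Thus $\widetilde B$ has the increments of $W$ on any finite union of intervals $\Gamma$ for which $\Gamma\cap(-\Gamma)$ is null.

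We will use a standard supremum bound. Let $P(t)=\sum_{|k|\le K}c_ke(kt)$, where the $c_k$ are independent and centered, with $\|c_k\|_{L^p}\le C_p\sigma_k$ for all $p$. The Marcinkiewicz--Zygmund inequality and Nikolskii's inequality $\|P\|_\infty\le CK^{1/p}\|P\|_p$ show that, for each $\iota>0$,
\begin{equation}\label{eq:sup}
\|P\|_\infty\le K^\iota\Big(\sum\sigma_k^2\Big)^{1/2}\qquad\text{w.o.p.}
\end{equation}
For $f=X^M$, let $f_{\le K}$ be the series truncated to $|k|\le K$, including the linear term. Summing \eqref{eq:sup} over dyadic blocks shows that $f$ is continuous and that, uniformly in $0\le M\le\infty$,
\begin{equation}\label{eq:tails}
\|f-f_{\le K}\|_\infty\le K^{-1/2+\iota},\qquad\|f'_{\le K}\|_\infty\le K^{1/2+\iota}\qquad\text{w.o.p.}
\end{equation}
The same bounds hold if some coefficients are replaced by zero.

\begin{lemma}\label{lem:det}
In each of the following situations, $\Phi(f)=\Phi(\tilde f)$.
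\begin{enumerate}[(i)]
\item $f=\tilde f$ on $T(f)\cup T(\tilde f)$.
\item $f=\tilde f$ outside a compact set $K$ disjoint from $T(f)$, and $\|f-\tilde f\|_\infty$ is small enough in terms of $f$ and $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The level case is immediate, so consider the frontier case. In (i), the connected set $O(\tilde f)$ meets $O(f)$ and avoids $\partial O(f)\subset\tilde f(J)$. Hence $O(\tilde f)\subset O(f)$. By symmetry the two sets are equal, and then so are the two sets of times.

In (ii), $f(K\cap J)$ is at positive distance from $\overline{O(f)}$, and therefore so is $\tilde f(K\cap J)$. Thus $\tilde f(J)$ avoids $O(f)$ and contains $\partial O(f)$. This gives $O(\tilde f)=O(f)$ and $T(\tilde f)=T(f)$.
\end{proof}

Let $\cC$ be the set of continuous $\omega:[-1,1]\to\C$ such that $\omega(0)=0$ lies on the frontier of $\omega$. In the frontier case,
\begin{equation}\label{eq:local}
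t\in T(f),\quad [t-r,t+r]\subset J\qquad\Longrightarrow\qquad f_{t,r}\in\cC.
\end{equation}

\begin{lemma}\label{lem:BM}
For every $\beta\in(0,2/3)$ there is $C$ such that
\begin{equation}\label{eq:beta}
\P\big(\dist(W|_{[-1,1]},\cC)\le s\big)\le Cs^\beta,\qquad s>0.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{The exploration}
Fix $\beta\in(1/2,2/3)$ in the frontier case and $\beta=1$ in the level case. Choose $\alpha$, and then define $\ep,r_0,\eta$, as follows:
\[
\tfrac14<\alpha<\min\big(\tfrac\beta2,\tfrac13\big),\qquad \ep:=\frac{4\alpha-1}{40}<\frac1{120},\qquad r_0:=\Big\lceil\frac{16}\ep\Big\rceil,\qquad \eta:=\frac1{4r_0}.
\]
Choose $\theta>0$ with $\frac\beta2(1-6\theta/\eta)>\alpha$. Let $N_0$ be a large power of $2$, and let $N_{j}$ be the least power of $2$ that is at least $N_{j-1}^{1+\eta}$. Define
\[
\delta_j:=N_j^{-1},\qquad \lambda_j:=\delta_j/\delta_{j-1},\qquad w_j:=\delta_{j-1}^{1+\theta},\qquad \rho_j:=\delta_j^{1/2-\theta}.
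\]
These are the mesh, the ratio of meshes, the window radius and the tolerance at level $j$. Since $\lambda_j\le\delta_j^{\eta/2}$,
\begin{equation}\label{eq:ratio}
\rho_j^2/w_j\le\lambda_j\delta_j^{-3\theta}\le\lambda_j^{1-6\theta/\eta}.
\end{equation}
Let $\cG_j=\delta_j\Z\cap[0,1)$, and let $\pi_jt$ be the largest point of $\cG_j$ not exceeding $t$. Let $\Sigma\subset\T$ consist of $0$, $1/2$, the endpoints of $J$ and their negatives.

For $j\ge1$ and $u\in\cG_j$ we define a test $D_j(u;f)$. If $\dist(u,\Sigma)\le\delta_{j-1}$, it is zero. Otherwise, with $\mathsf L_jf$ the piecewise linear interpolation of $f$ on $\delta_j\Z$, set
\[
D_j(u;f):=\begin{cases}\sqrt{w_j}\,\dist\big((\mathsf L_jf)_{u,w_j},\cC\big)&\text{in the frontier case},\\ |\Re f(u)-x_0|&\text{in the level case}.\end{cases}
\]
The test depends only on the values of $f$ at the points of $\cG_j$ within $\delta_{j-1}$ of $u$. It is a $2$-Lipschitz function of these values in the supremum norm.

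Call $f$ \emph{regular at level $j$} if $|f(s)-f(t)|\le\rho_j/3$ whenever $|s-t|\le\delta_j$. By \eqref{eq:tails}, each $X^M$ is regular at level $j$ w.o.p.\ in $N_j$. By \eqref{eq:local} and the triangle inequality,
\begin{equation}\label{eq:pass}
t\in T(f)\cap[0,1),\quad f\text{ regular at level }j\qquad\Longrightarrow\qquad D_j(\pi_jt;f)\le\rho_j.
\end{equation}

Given a starting level $n_0$, define weights by $\chi_{n_0}\equiv1$ and
\[
\chi_j(u):=\chi_{j-1}(\pi_{j-1}u)\,\big(2\rho_j-D_j(u;f)\big)_+,\qquad j>n_0,\ u\in\cG_j.
\]
A point $u\in\cG_j$ is \emph{alive} at level $j$ if $\chi_j(u)>0$. The \emph{record} of $f$ is
\[
\Psi_{n_0}(f):=\big(\chi_j(u),\ \chi_j(u)f(u)\big)_{j\ge n_0,\ u\in\cG_j}.
\]
The map $\Psi_{n_0}$ is continuous from $C([0,1];\C)$ to a countable product of Euclidean spaces. The record determines the alive points and the values of $f$ at them.

The record depends on only a small part of $f$. Let $m<n$, and let $\cS=(\cS_j)_{m\le j<n}$ be sets with $\cS_j\subset\cG_j$ and $\cS_m=\cG_m$. Define
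\begin{equation}\label{eq:A}
A(\cS):=\bigcup_{j=m+1}^n\big\{v\in\cG_j:\dist(v,\pm\cS_{j-1})\le2\delta_{j-1}\big\}\subset\cG_n.
\end{equation}
This set is symmetric and contains $\cG_{m+1}$. For $A\subset\cG_n$, let $\bar A$ be the union of $A$ and all arcs $[u,u+\delta_n]$ with both endpoints in $A$.

\begin{lemma}\label{lem:locality}
Suppose that $n_0\le m$ and that each $\cS_j$ contains the points that are alive for $f$ at level $j$. Let $A=A(\cS)$. If $\tilde f=f$ on $\bar A$, then $\Psi_{n_0}(\tilde f)=\Psi_{n_0}(f)$.
\end{lemma}

\begin{proof}
We use induction on the level $j$. Levels $j\le m+1$ use only points of $\cG_{m+1}$. For larger $j$ it suffices to consider $u\in\cG_j$ whose parent $\pi_{j-1}u$ is alive. The entries at $u$ use points of $\cG_j$ within $\delta_{j-1}$ of $u$. If $j\le n$, these lie in $A$. If $j>n$, they lie within $\delta_{n-1}+\delta_n$ of the alive point $\pi_{n-1}u$, and hence in $\bar A$.
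\end{proof}

\subsection{Coupling with Gaussian high frequencies}
Let $m(n)$ be the least $m$ with $N_m\ge N_n^\ep$. Let $\ell_n$ be the power of $2$ in $[N_n^{\ep-1},2N_n^{\ep-1})$, and put $M_n:=1/(32\ell_n)$. Both $m(n)$ and $M_n$ are nondecreasing and tend to infinity, while $n-m(n)$ is bounded.

\begin{proposition}\label{prop:block}
For large $n$, all $n_0\le m(n)$ and all $M_{n-1}\le M\le M_n$,
\[
d_{\rm TV}\big(\Law\Psi_{n_0}(X^M),\Law\Psi_{n_0}(X^{M_n})\big)\le CN_n^{-\ep}.
\]
\end{proposition}

\begin{lemma}\label{lem:fixed}
For every $M$ and every fixed $t\in(0,1)\setminus\Sigma$, we have $\P(t\in T(X^M))=0$.
\end{lemma}

Both statements are proved in Section~\ref{sec:block}. The first yields the coupling.

\begin{proposition}\label{prop:couple}
For every $M\ge1$ there is a coupling under which, with probability at least $1-CM^{-\ep}$, we have $X=X^M$ on $T(X)\cup T(X^M)$.
\end{proposition}

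\begin{proof}
We may assume that $M$ is large. Choose $n$ with $M_{n-1}\le M<M_n$, and set $n_0=m(n)$. Summing Proposition~\ref{prop:block} over successive blocks shows that the records of $X^M$ and $X^{M_{n'}}$ are within $CN_n^{-\ep}$ in total variation, for every $n'\ge n$.

As $n'\to\infty$, the series $X^{M_{n'}}$ converges uniformly in probability to $X$. The record is continuous, and total variation is lower semicontinuous under weak convergence. The same bound therefore holds for the records of $X^M$ and $X$. Couple these records maximally, and sample the paths from their conditional laws given the records.

With probability at least $1-CN_n^{-\ep}$, the records agree and both paths are regular at all levels $j>n_0$. On this event, let $t\in T(X)\cup T(X^M)$ with $t<1$. By \eqref{eq:pass}, each $\pi_jt$ is alive, so $X(\pi_jt)=X^M(\pi_jt)$. Letting $j\to\infty$ gives $X(t)=X^M(t)$. At $t=1$ both paths equal $z_0$. Finally, $N_n\ge M$.
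\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The coupling statement follows from Proposition~\ref{prop:couple} and Lemma~\ref{lem:det}(i). It remains to prove $\Law\Phi(X^M)\ll\Law\Phi(B)$ for each finite $M$, since we can then let $M\to\infty$.

Let $\mathcal N$ be a Borel set with $\P(\Phi(B)\in\mathcal N)=0$. For $y\in(\R^q)^{2M}$, put
\[
U_y:=\sum_{0<|k|\le M}y_k\phi_k+\sum_{|k|>M}\gamma_k\phi_k.
\]
By Fubini's theorem, $\P(\Phi(\cX U_{y})\in\mathcal N)=0$ for Lebesgue-almost every $y$. Now fix an arbitrary $y$, and choose $y^j\to y$ with this property.

Let $I\subset(0,1)$ be a nondegenerate closed interval, and let $\psi\ge0$ be a nonzero smooth function supported in $I$. Let $\Pi$ be the $L^2$ projection onto $\R^q$-valued trigonometric polynomials of degree at most $M$. On that space the map $P\mapsto\Pi(\psi P)$ is positive definite. So there are deterministic polynomials $P_j\to0$ with $\Pi(\psi P_j)=U_{y^j}-U_y$.

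The function $U_y+\psi P_j-U_{y^j}$ is deterministic, smooth, and has no frequencies $|k|\le M$. By the Cameron--Martin theorem, $U_y+\psi P_j$ and $U_{y^j}$ have equivalent laws. Hence, almost surely,
\[
\Phi\big(\cX(U_y+\psi P_j)\big)\notin\mathcal N\quad\text{for all }j.
\]
The path $\cX(U_y+\psi P_j)$ equals $\cX U_y$ outside $\pm I$ and converges to it uniformly. Lemma~\ref{lem:det}(ii) gives
\[
\P\big(\Phi(\cX U_y)\in\mathcal N,\ T(\cX U_y)\cap\pm I=\emptyset\big)=0.
\]
Integrating over $y$ gives the same identity for $X^M$. Finally, let $I$ shrink to a point $t\notin\Sigma$. The set $T(X^M)$ is closed, and by Lemma~\ref{lem:fixed} it almost surely contains neither $t$ nor $1-t$. Thus $\P(\Phi(X^M)\in\mathcal N)=0$. \qed

\section{Proof of Proposition \ref{prop:block}}\label{sec:block}

Write $N=N_n$, $m=m(n)$, $\ell=\ell_n$, $\Psi=\Psi_{n_0}$ and $\fB=\{k:M<|k|\le M_n\}$. Every $k\in\fB$ satisfies $cN^{1-2\ep}\le|k|<N/2$.

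For $A\subset\cG_n$, let $\hat A(k)=\sum_{u\in A}e(ku)$. The \emph{additive energy} of $A$ is
\begin{equation}\label{eq:energy}
\En(A):=\#\{(u_1,\dots,u_4)\in A^4:u_1+u_2=u_3+u_4\text{ in }\T\}=\frac1N\sum_{k\bmod N}|\hat A(k)|^4.
\end{equation}
The open arcs $(j\ell,(j+1)\ell)$ are called \emph{cells}. We say that $A$ is \emph{thin} if $\En(A)\le N^{2-34\ep}$ and every cell contains a point of $\cG_n\setminus A$. Subsets of thin sets are thin. For a path $f$, define
\[
\cS^*_j(f):=\{u\in\cG_j:D_i(\pi_iu;f)\le4\rho_i\text{ for all }m<i\le j\},\qquad A^*(f):=A(\cS^*(f)).
\]

Let $\cH$ be $H^1(\T;\R^q)$ with the norm $\|h\|_\cH^2=\int(|h'|^2+N^2|h|^2)$. Let $\cH_>$ be the subspace with no frequencies $|k|\le M_n$. With new standard Gaussians $\gamma_k'$, the process
\[
Z(t):=\sum_{|k|>M_n}\gamma'_k\,\frac{\cas(2\pi kt)}{\sqrt{4\pi^2k^2+N^2}}
\]
has Cameron--Martin space $\cH_>$. Its coefficient variances are smaller than those of $\sum_{|k|>M_n}\gamma_k\phi_k$. We can therefore write, in law,
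\begin{equation}\label{eq:split}
X^M=\cX\big(y+z(\xi)+Z\big),\qquad X^{M_n}=\cX\big(y+z(\gamma)+Z\big),\qquad z(x):=\sum_{k\in\fB}x_k\phi_k.
\end{equation}
Here $y$ is a random continuous function, the same in both formulas, and $y$, $Z$, $(\xi_k)_{k\in\fB}$, $(\gamma_k)_{k\in\fB}$ are independent.

We next introduce noisy local observations of $z(x)$. For $u\in\cG_n$, let $\vartheta_u(t)=(1-N\dist(t,u))_+$. Let $E_u=\{\vartheta_uz(x):x\in(\R^q)^\fB\}$, with the inner product of $\cH$. Set $\Lambda=28N^\ep$ and
\[
Y_u:=\Lambda\vartheta_uz(x)+\zeta_u,\qquad Y'_u:=\Lambda\vartheta_uz(x)+\zeta'_u,
\]
where the $\zeta_u,\zeta'_u$ are independent standard Gaussian vectors of $E_u$.

A \emph{decision tree} reads coordinates of its input one at a time, each chosen measurably from the values already read. It then outputs a measurable function of those values. A \emph{thin tree} is a decision tree $F(Y,Y')\in[0,1]$ that reads whole sites $(Y_u,Y'_u)$ and outputs zero unless the set of sites read is thin. For such a tree we put $\mathsf p(x):=\E F(Y,Y')$. This function is smooth, with bounded derivatives of all orders.

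We prove three statements.
\begin{enumerate}[(A)]
\item For every $0\le M'\le\infty$, the set $A^*(X^{M'})$ is thin with probability at least $1-CN^{-\ep}$.
\item For each Borel set $\mathcal R$ of records, there are thin trees $F_y$, depending measurably on $y$, such that for both $x=\xi$ and $x=\gamma$,
\[
\big|\P\big(\Psi(\cX(y+z(x)+Z))\in\mathcal R\big)-\E\,\mathsf p_y(x)\big|\le CN^{-\ep}.
\]
\item For every thin tree, every $x$, and all $i_1,i_2,\ldots\in\{1,\dots,q\}$,
\begin{align*}
\Big|\sum_{k\in\fB}\partial_{k,i_1}\cdots\partial_{k,i_r}\mathsf p(x)\Big|&\le CN^{-4\ep}&&(4\le r\le11),\\
|\partial_{k,i_1}\cdots\partial_{k,i_{12}}\mathsf p(x)|&\le CN^{-6/5+\ep}&&(k\in\fB).
\end{align*}
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:block}, assuming {\rm(A)--(C)}]
We use the cumulant expansion (see \cite{Bar86,LP09}). Let $\kappa$ denote the joint cumulants of the coordinates of $\xi_k$. For $h:\R^q\to\R$ with bounded derivatives,
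\[
\E[\xi_{k,i}h(\xi_k)]=\sum_{r=2}^{11}\frac1{(r-1)!}\sum_{i_2,\dots,i_r}\kappa_{i,i_2,\dots,i_r}\,\E[\partial_{i_2}\cdots\partial_{i_r}h(\xi_k)]+O(\|\nabla^{11}h\|_\infty).
\]
Indeed, the formula is exact for polynomials of degree at most $10$, and Taylor's theorem bounds the rest.

Put $x(s)=s\xi+\sqrt{1-s^2}\,\gamma$ and differentiate $\E\,\mathsf p_y(x(s))$ in $s\in(0,1)$. Apply the expansion to each $\xi_k$ and Gaussian integration by parts to each $\gamma_k$. The terms with $r=2$ cancel, and those with $r=3$ vanish. The cumulants do not depend on $k$, so (C) gives
\[
\Big|\frac d{ds}\E\,\mathsf p_y(x(s))\Big|\le CN^{-4\ep}+C|\fB|N^{-6/5+\ep}\le CN^{-\ep}.
\]
Integrate in $s$, apply (B), and take the supremum over $\mathcal R$.
\end{proof}

\subsection{Proof of (A): the explored set is thin}
Let $f=X^{M'}$. Let $\mathcal F_i$ be generated by its coefficients with $|k|\le N_i$, and let $\Omega_{i}:=\{\|f'_{\le N_{i-1}}\|_\infty\le w_i^{-1/2}\}\in\mathcal F_{i-1}$. Points $u_1,\dots,u_r$ are \emph{$d$-separated} if each $u_l$ is at distance at least $d$ from $\Sigma$ and from $\pm u_{l'}$ for all $l'\ne l$.

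\begin{lemma}\label{lem:level}
Let $i$ be large, let $1\le r\le r_0$, and let $u_1,\dots,u_r\in\cG_i$ be $\delta_{i-2}$-separated. On $\Omega_i$,
\[
\P\Big(\max_lD_i(u_l;f_{\le N_i})\le5\rho_i\ \Big|\ \mathcal F_{i-1}\Big)\le\lambda_i^{\alpha r}.
\]
\end{lemma}

\begin{proof}
The tests involve at most $3r/\lambda_i$ values of the path. Mollify the indicator of $\{\max_lD_i\le\frac{11}2\rho_i\}$ at scale $\rho_i/8$ in each real coordinate. The result lies between the indicators with thresholds $5\rho_i$ and $6\rho_i$, and its third partial derivatives are $O(\rho_i^{-3})$. Replace the coefficients with $N_{i-1}<|k|\le N_i$ by Gaussians, one at a time. By Taylor's theorem, the total error is at most
\[
C\lambda_i^{-3}\rho_i^{-3}\sum_{|k|>N_{i-1}}|k|^{-3}\le C\lambda_i^{-9/2}N_{i-1}^{-1/2}\le C\lambda_i^{r_0}.
\]
Next add Gaussian coefficients for $|k|>N_i$. By \eqref{eq:tails}, this changes each test by at most $\rho_i$, w.o.p.

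Let $h=f_{\le N_{i-1}}$, which is fixed by the conditioning, and let $B_>$ be the Gaussian series over $|k|>N_{i-1}$, without linear term. It suffices to show, for every $p>1$, that
\begin{equation}\label{eq:gausslevel}
\P\Big(\max_lD_i(u_l;h+B_>)\le7\rho_i\Big)\le C_p\big(\rho_i/\sqrt{w_i}\big)^{\beta r/p}.
\end{equation}
Indeed, by \eqref{eq:ratio} and the choice of $\theta$, the right side is $o(\lambda_i^{\alpha r})$ when $p$ is close to $1$.

\emph{Frontier case.} The path $h+B_>$ is regular at level $i$ w.o.p. When it is, the event in \eqref{eq:gausslevel} implies
\[
\dist\big((h+B_>)_{u_l,w_i},\cC\big)\le8\rho_i/\sqrt{w_i}\qquad\text{for all }l.
\]
This event depends only on the increments in $\Gamma=\bigcup_l[u_l-w_i,u_l+w_i]$. The windows are disjoint and $\Gamma\cap(-\Gamma)=\emptyset$.

By \eqref{eq:cov}, the increments of $B_>$ on $\Gamma$ have covariance $\mathrm{Id}-K$ relative to those of $W$, where $K\ge0$ is the covariance of the omitted frequencies. The operator $K$ has finite rank, and $\operatorname{tr}K\le CN_{i-1}w_i\le1/2$. So the law of these increments has density at most $\det(\mathrm{Id}-K)^{-1/2}\le\sqrt2$ with respect to the Brownian law. Moreover, $\int_\Gamma|h'|^2\le2r$ on $\Omega_i$. The Cameron--Martin formula, H\"older's inequality, independence of Brownian increments and \eqref{eq:beta} now give \eqref{eq:gausslevel}.

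\emph{Level case.} Write $B_>=V-V(0)$, where $V(t)=\sum_{|k|>N_{i-1}}g_ke(kt)/(2\pi ik)$. Then
\[
\E[\Re V(s)\Re V(t)]=\tfrac12\big(\Theta(s-t)-(\Re\tau)\,\Theta(s+t)\big),\qquad\Theta(t):=\sum_{|k|>N_{i-1}}\frac{e(kt)}{(2\pi k)^2}.
\]
We have $\Theta(0)\ge c\delta_{i-1}$, and summation by parts gives $|\Theta(t)|\le C\delta_{i-1}^2/\dist(t,\Z)$. The covariance matrix of $(\Re B_>(u_l))_l$ is thus the sum of $\frac12\Theta(0)\mathrm{Id}$, a nonnegative matrix coming from $V(0)$, and an error $O(\delta_{i-1}^2/\delta_{i-2})=o(\delta_{i-1})$. It is therefore at least $c\delta_{i-1}\mathrm{Id}$. Bounding the Gaussian density gives the estimate $(C\rho_i/\sqrt{\delta_{i-1}})^r$, which implies \eqref{eq:gausslevel}.
\end{proof}

Let $\Omega$ be the event that $\Omega_i$ holds and $\|f-f_{\le N_i}\|_\infty\le\rho_i/2$ for all $m<i\le n$. Since $N_m\ge N^\ep$, it holds w.o.p.\ in $N$. Given $u_1,\dots,u_r\in\cG_j$ with $r\le r_0$, let $s_i$ be the largest size of a $2\delta_{i-2}$-separated subfamily. The sequence $s_i$ is nondecreasing, and $\pi_i$ maps such a subfamily to a $\delta_{i-2}$-separated one. Successive conditioning in Lemma~\ref{lem:level} gives, for $m\le j<n$,
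\begin{equation}\label{eq:multi}
\P\big(\Omega,\ u_1,\dots,u_r\in\cS_j^*\big)\le\prod_{i=m+1}^j\lambda_i^{\alpha s_i}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
By \eqref{eq:pass} and \eqref{eq:multi} with $r=1$, the probability in question is at most $(\delta_{n-1}/\delta_{m(n)})^\alpha+o(1)$. This tends to zero as $n\to\infty$.
\end{proof}

We now check the two requirements of thinness.

\subsubsection*{Additive energy}
Fix $m\le j<n$. There are $N_j^3$ quadruples in $\cG_j$ with $u_1+u_2=u_3+u_4$. For each, let $i_1$ be the last $i\in(m,j]$ with $s_i=0$, and let $i_2$ be the last with $s_i\le3$. Either index is set to $m$ if there is no such $i$. The right side of \eqref{eq:multi} is at most $(\delta_{i_2}/\delta_{i_1})^\alpha(\delta_j/\delta_{i_2})^{4\alpha}$.

If $i_1>m$, all four points are within $2\delta_{i_1-2}$ of $\Sigma$. If $i_2>m$, some $u_l$ is within $2\delta_{i_2-2}$ of $\Sigma$ or of $\pm u_{l'}$ for some $l'\ne l$. In a uniformly chosen quadruple, any three coordinates are independent and uniform. Choose three that include $l$ and, when present, $l'$. Since $N^\ep\delta_{m-2}\ge1$, the proportion of quadruples with given $(i_1,i_2)$ is in all cases at most
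\[
C(N^\ep\delta_{i_1-2})^2(N^\ep\delta_{i_2-2})\le CN^{4\ep}\delta_{i_1}^2\delta_{i_2}.
\]
Here we used $\delta_{i-2}\le4N^{2\eta}\delta_i$. There are boundedly many pairs $(i_1,i_2)$, and $\alpha<1/3$. Hence
\[
\E\big[\En(\cS_j^*);\Omega\big]\le CN^{4\ep}\max_{i_1,i_2}N_j^{3-4\alpha}N_{i_2}^{3\alpha-1}N_{i_1}^{\alpha-2}\le CN^{3-4\alpha+4\ep}=CN^{2-36\ep}.
\]
By Markov's inequality, with probability at least $1-CN^{-\ep}$ all these energies are at most $N^{2-35\ep}$. The set $A^*$ is a union of at most $CN^\eta$ translates of the sets $\cS_j^*$ and $-\cS_j^*$. By \eqref{eq:energy} and monotonicity, $\En^{1/4}$ is subadditive over unions. Thus $\En(A^*)\le CN^{4\eta+2-35\ep}\le N^{2-34\ep}$.

\subsubsection*{Gaps}
In a given cell, greedily choose deterministic points $v_1,\dots,v_{r_0}\in\cG_n\setminus\cG_{n-1}$ that are $c_0\ell$-separated, where $c_0>0$ depends only on $r_0$. Suppose that they all lie in $A^*$. By \eqref{eq:A}, there are $u_l\in\cS^*_{n-1}$ within $2\delta_{n-1}$ of $\pm v_l$. There are at most $10^{r_0}$ possible families $(u_l)$. Each is $c_0\ell/2$-separated, because $\delta_{n-1}\le2N^{\eta-1}=o(\ell)$.

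Let $i_0$ be the first $i$ with $\delta_{i-2}\le c_0\ell/4$. Then $\delta_{i_0-1}\ge c\ell N^{-2\eta}$ and $m<i_0<n$. Also $s_i=r_0$ for $i\ge i_0$. By \eqref{eq:multi}, the probability that $\Omega$ holds and all $v_l$ lie in $A^*$ is at most
\[
C(\delta_{n-1}/\delta_{i_0-1})^{\alpha r_0}\le CN^{(3\eta-\ep)\alpha r_0}\le CN^{-2}.
\]
A union bound over the cells completes the proof of (A). \qed

\subsection{Proof of (B): simulation by a decision tree}
The gaps of a thin set allow us to remove the low frequencies of a function without changing it on that set.

\begin{lemma}\label{lem:ext}
If $A$ is thin, there is a linear map $\mathcal E_A:\cH\to\cH_>$ of norm at most $\Lambda/2$ such that $\mathcal E_Ah=h$ on $\bar A$ for all $h$.
\end{lemma}

\begin{proof}
Choose one point $u\in\cG_n\setminus A$ in each cell, and let $\psi$ be the sum of the corresponding functions $\ell N\vartheta_u$. Then $\psi$ vanishes on $\bar A$ and has mean $1$ on each cell. Also $0\le\psi\le\ell N$ and $|\psi'|\le\ell N^2$. For a trigonometric polynomial $P$ of degree at most $M_n$,
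\[
\Big|\int(\psi-1)|P|^2\Big|\le\ell\int\big|(|P|^2)'\big|\le4\pi M_n\ell\,\|P\|_2^2\le\tfrac12\|P\|_2^2.
\]
Let $\Pi$ be the projection onto these polynomials. By the last bound, the equation $\Pi(\psi P)=\Pi h$ has a unique solution $P$, and $\|P\|_2\le2\|h\|_2\le2\|h\|_\cH/N$. Set $\mathcal E_Ah=h-\psi P$. Then
\[
\|\psi P\|_\cH\le3\ell N^2\|P\|_2\le6\ell N\|h\|_\cH,
\]
so $\|\mathcal E_A\|\le7\ell N\le14N^\ep$.
\end{proof}

For thin $A$, define
\[
H_A:\bigoplus_{u\in A}E_u\to\cH_>,\qquad H_A\big((h_u)_u\big):=\Lambda^{-1}\mathcal E_A\sum_{u\in A}h_u.
\]
At most two of the $\vartheta_u$ are nonzero at any point, so $\|H_A\|\le1$. It follows that there is a continuous Gaussian process $Z_A$, independent of everything else, such that
\begin{equation}\label{eq:ZA}
H_A\zeta'+Z_A\ \text{ has the law of }Z.
\end{equation}
To construct it, let $\sigma_j\in(0,1]$ be the nonzero singular values of $H_A$, with orthonormal singular vectors $h_j\in\cH_>$. In an independent copy of $Z$, multiply the Gaussian coefficient of each $h_j$ by $\sqrt{1-\sigma_j^2}$.

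The tree $F_y$ works in two stages.

\emph{Stage 1.} For $u\in\cG_n$ put $\widehat U(u)=y(u)+\Lambda^{-1}Y_u(u)$, and let $\hat f=\cX\widehat U$ on $\cG_n$. Starting from $\widehat\cS_m=\cG_m$, compute
\[
\widehat\cS_j:=\{u\in\cG_j:\pi_{j-1}u\in\widehat\cS_{j-1},\ D_j(u;\hat f)<3\rho_j\},\qquad m<j<n.
\]
This needs only sites of $A:=A(\widehat\cS)$, and it does not use $Y'$. Read the remaining sites of $A$. If $A$ is not thin, output zero.

\emph{Stage 2.} Otherwise put $\widetilde U=y+H_AY'+Z_A$. Output the probability, over $Z_A$ only, that $\Psi(\cX\widetilde U)\in\mathcal R$.

This is a thin tree. To analyze it, let $\widetilde Z=H_A\zeta'+Z_A$ if $A$ is thin, and let $\widetilde Z$ be an independent copy of $Z$ otherwise. The set $A$ is a function of $(y,x,\zeta)$. Hence, by \eqref{eq:ZA}, $\widetilde Z$ has the law of $Z$ and is independent of $(y,x,\zeta)$. So
\[
f:=\cX(y+z(x)+\widetilde Z)
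\]
has the law of the corresponding series in \eqref{eq:split}.

We have $\sum_{u\in A}\vartheta_u=1$ on $\bar A$. When $A$ is thin, this gives $\widetilde U=y+z(x)+\widetilde Z$ on $\bar A$. Since $\bar A$ is symmetric and contains $0$,
\begin{equation}\label{eq:agree}
\cX\widetilde U=f\quad\text{on }\bar A.
\end{equation}

The inequality $\|h\|_\infty^2\le CN^{-1}\|h\|_\cH^2$ shows that each $\zeta_u(u)$ has variance $O(1/N)$. Together with \eqref{eq:sup}, applied to the frequency blocks of $Z$, this gives $\max_{\cG_n}|\hat f-f|\le\rho_n/2$ w.o.p. On that event, $|D_j(u;\hat f)-D_j(u;f)|\le\rho_j$ for $j\le n$. Therefore
\[
\{\text{points alive for $f$ at level }j\}\subset\widehat\cS_j\subset\cS_j^*(f),\qquad m\le j<n.
\]
If in addition $A^*(f)$ is thin, then $A$ is thin, and Lemma~\ref{lem:locality} with \eqref{eq:agree} gives $\Psi(\cX\widetilde U)=\Psi(f)$. By (A), all this happens with probability at least $1-CN^{-\ep}$. \qed

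\subsection{Proof of (C): derivatives of a decision tree}
For a tensor $\mathsf T$ indexed by $\mathcal J^r$ and a set $S\subset\mathcal J$, write $\|\mathsf T\|_S^2=\sum_{\mathbf j\in S^r}\mathsf T_{\mathbf j}^2$. The next lemma says that choosing $S$ adaptively costs only logarithmic factors.

\begin{lemma}\label{lem:tree}
Fix $r,D\ge1$, and suppose that $|\mathcal J|\le N^D$ and $\|\mathsf T\|_{\mathcal J}\le N^D$. Let $F:\R^{\mathcal J}\to[0,1]$ be a decision tree. Suppose that the set $S$ of coordinates read satisfies $\|\mathsf T\|_S\le b$ whenever $F\ne0$. Then, for standard Gaussian $\zeta$ and every $v\in\R^{\mathcal J}$,
\[
\Big|\sum_{\mathbf j\in\mathcal J^r}\mathsf T_{\mathbf j}\,\partial_{\mathbf j}\E F(v+\zeta)\Big|\le C_{r,D}(\log N)^r(b+N^{-2}).
\]
\end{lemma}

\begin{proof}
A translate of a decision tree is a decision tree, so take $v=0$. Symmetrizing $\mathsf T$ increases none of the norms, so assume that $\mathsf T$ is symmetric.

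Write $\zeta_j=\omega_j(1)$ for independent real Brownian motions $\omega_j$. Run the tree in continuous time, reading coordinate $j$ by revealing $\omega_j$ during one unit of time. Let $s_j(t)\in[0,1]$ be the time spent on $j$ up to time $t$. The processes $\zeta_j(t)=\omega_j(s_j(t))$ are orthogonal continuous martingales with quadratic variations $s_j(t)$.

Let $\mathrm{He}_\nu(\cdot\,;s)$ be the monic Hermite polynomial with variance parameter $s$. For a tuple $\mathbf j$ in which $j$ occurs $\nu_j$ times, put $\mathrm H_{\mathbf j}(t)=\prod_j\mathrm{He}_{\nu_j}(\zeta_j(t);s_j(t))$. This is the conditional expectation of $\prod_j\mathrm{He}_{\nu_j}(\zeta_j;1)$ given what has been revealed. For $0\le p\le r$ and $\mathbf i\in\mathcal J^p$, set
\[
Q_{\mathbf i}(t):=\sum_{\mathbf j\in\mathcal J^{r-p}}\mathsf T_{\mathbf i\mathbf j}\mathrm H_{\mathbf j}(t),\qquad Q_{\mathbf i}^*:=\sup_t|Q_{\mathbf i}(t)|.
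\]
By Gaussian integration by parts, the sum in the lemma equals $\E[F(\zeta)Q_\emptyset(\infty)]$. Orthogonality of Hermite polynomials gives $\E Q_{\mathbf i}(\infty)^2\le r!N^{2D}$.

For $p=r$ we have $Q_{\mathbf i}=\mathsf T_{\mathbf i}$. For $p<r$ we have $Q_{\mathbf i}(0)=0$, and It\^o's formula gives $dQ_{\mathbf i}=(r-p)\sum_jQ_{\mathbf ij}\,d\zeta_j$. Consequently
\begin{equation}\label{eq:qv}
\langle Q_{\mathbf i}\rangle_\infty\le r^2\sum_{j\in S}(Q^*_{\mathbf ij})^2.
\end{equation}

Let $D'=(r+4)D+4$. Markov's inequality gives $\P(\langle Q_{\mathbf i}\rangle_\infty>N^{D'})\le r!N^{2D-D'}$. The exponential martingale inequality gives
\[
\P\big(Q_{\mathbf i}^*\ge\sqrt s\log N,\ \langle Q_{\mathbf i}\rangle_\infty\le s\big)\le2e^{-(\log N)^2/2}.
\]
Apply it with every power $s$ of $2$ in $[N^{-D'},2N^{D'}]$, and take a union bound over all $\mathbf i$ of length less than $r$. Outside an event of probability $CN^{-2D-4}$, all these $\mathbf i$ satisfy
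\[
(Q^*_{\mathbf i})^2\le2(\log N)^2\big(\langle Q_{\mathbf i}\rangle_\infty+N^{-D'}\big).
\]
Alternating this bound with \eqref{eq:qv} yields $(Q_\emptyset^*)^2\le C(\log N)^{2r}(\|\mathsf T\|_S^2+N^{-4})$. By Cauchy--Schwarz, the exceptional event contributes $O(N^{-2})$ to $\E[F(\zeta)Q_\emptyset(\infty)]$. The lemma follows.
\end{proof}

Choose an orthonormal basis in each $E_u$. The input $(Y,Y')$ then has at most $2N^2$ coordinates. Differentiating $\mathsf p$ in $x_{k,i}$ means differentiating in the direction $v_{k,i}$ whose two components at site $u$ both equal $\Lambda\vartheta_u\phi_k\mathbf e_i$. Restricted to the sites of a set $A$, the inner product of $v_{k,i}$ and $v_{l,i}$ is
\[
G_{kl}:=2\Lambda^2\sum_{u\in A}\langle\vartheta_u\phi_k,\vartheta_u\phi_l\rangle_\cH.
\]
Write $e_k(t)=e(kt)$. By translation,
\[
\langle\vartheta_ue_k,\vartheta_ue_l\rangle_\cH=e((k-l)u)\langle\vartheta_0e_k,\vartheta_0e_l\rangle_\cH,
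\]
and the last inner product is $O(N)$ for $|k|,|l|\le N$. Expanding $\cas$ in exponentials and using $|k|,|l|\ge cN^{1-2\ep}$, we obtain
\[
|G_{kl}|\le CN^{-1+6\ep}\big(|\hat A(k-l)|+|\hat A(k+l)|\big),\qquad k,l\in\fB.
\]
If $A$ is thin, \eqref{eq:energy} gives $|\hat A|\le N^{3/4}$, and therefore
\begin{equation}\label{eq:G}
\max_{k,l}|G_{kl}|\le CN^{-1/5},\qquad\sum_{k,l\in\fB}G_{kl}^4\le CN^{-4+24\ep}\cdot N^2\En(A)\le CN^{-10\ep}.
\end{equation}

For $4\le r\le11$, take $\mathsf T=\sum_{k\in\fB}v_{k,i_1}\otimes\dots\otimes v_{k,i_r}$. Its squared norm on the sites of a thin set is $\sum_{k,l}G_{kl}^r\le CN^{-10\ep}$. For the second bound in (C), take $\mathsf T=v_{k,i_1}\otimes\dots\otimes v_{k,i_{12}}$. Its restricted norm is $G_{kk}^6\le CN^{-6/5}$. The unrestricted norms are polynomial in $N$, so Lemma~\ref{lem:tree} gives both bounds. \qed

\section{Generalizations and open questions}\label{sec:general}

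\subsection{Other exceptional times}
The proof of Proposition~\ref{prop:couple} used the frontier only through \eqref{eq:beta} with some $\beta>1/2$, and through \eqref{eq:local} at the radii $w_j$. These radii are as small as we wish when $N_0$ is large. We have therefore proved the following.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:conds}. Let $\cC\subset C([-1,1];\C)$ be any nonempty set satisfying \eqref{eq:beta} for some $\beta>1/2$. Fix $r_*>0$, and let $T(f)$ be the set of $t\in J$ such that $f_{t,r}\in\cC$ whenever $r\le r_*$ and $[t-r,t+r]\subset J$. There are $C,\ep>0$ such that, for every $M\ge1$, the series $X$ and $X^M$ can be coupled with
\[
\P\big(X=X^M\text{ on }T(X)\cup T(X^M)\big)\ge1-CM^{-\ep}.
\]
\end{theorem}

Under Brownian scaling, the exponent $\beta$ corresponds to a set of times of dimension $1-\beta/2$. The condition $\beta>1/2$ thus corresponds to dimension below $3/4$.

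\subsection{Singularity above dimension $3/4$}
Let $\kappa_4:=\E|a|^4-2-|\tau|^2$. It equals $-2$ for random signs. It equals $-1$ for Steinhaus variables, for Sato--Tate variables and for $(\pm1\pm i)/\sqrt2$.

\begin{theorem}\label{thm:sing}
Assume \eqref{eq:conds} and $\kappa_4\ne0$. If $\mathcal K\subset[0,1/2]$ is compact and has upper box dimension greater than $3/4$, then the laws of $X|_{\mathcal K}$ and $B|_{\mathcal K}$ are mutually singular.
\end{theorem}

\begin{proof}
Consider families of intervals $I_1,\dots,I_K$ with disjoint interiors, endpoints in $\mathcal K$, and lengths in $(1/(2N),1/N]$ for some dyadic $N$. The ratio $K/N^{3/4}$ is unbounded over such families. Otherwise, sorting the gaps between consecutive points by length would bound the size of every $\delta$-separated subset of $\mathcal K$ by $C\delta^{-3/4}$.

Add $(g_0-z_0)t$ to both processes, with $g_0$ independent. This cannot increase their total variation distance. Put $a_0=g_0$. Given a family as above, let
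\[
\psi_j(k)=|I_j|^{-1/2}\int_{I_j}e(kt)\,dt,\qquad p_{kl}=\sum_j\overline{\psi_j(k)}\psi_j(l),\qquad Q=\sum_{k,l}|p_{kl}|^4.
\]
The matrix $(p_{kl})$ is an orthogonal projection of rank $K$. For $|k|\le N/2$ we have $p_{kk}\ge cK/N$. Thus $Q\ge cK^4/N^3$, which can be made arbitrarily large.

Let $\Delta_j$ be the increment over $I_j$ divided by $|I_j|^{1/2}$. Define
\[
u_k=\sum_j\overline{\psi_j(k)}\Delta_j,\qquad S=\sum_k\big(|u_k|^4-4p_{kk}|u_k|^2+2p_{kk}^2\big).
\]
By \eqref{eq:cov}, $\E u_k\bar u_l=p_{kl}$ and $\E u_ku_l=0$ in both models. In the Gaussian model, $S$ belongs to the fourth Wiener chaos and has mean $0$ and variance $4Q$. In the other model $u_k=\sum_lp_{kl}a_l$, so
\[
\E S=\kappa_4\sum_k\sum_{l\ne0}|p_{kl}|^4=\kappa_4Q+O(1).
\]

To bound the variance, expand $S$ in products of Hermite polynomials of total degree four in the real coordinates of the coefficients. By the Gaussian computation, the squared coefficients of this expansion sum to at most $4Q$. Group the factors of each product by frequency. If a product involves at least two frequencies, each group has degree at most three, and so has mean zero by \eqref{eq:conds}. After we center the single-frequency terms, products with different sets of frequencies are therefore orthogonal. Each set carries boundedly many products, each with bounded second moment. Hence $\operatorname{Var}S\le CQ$.

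Chebyshev's inequality shows that the total variation distance is at least $1-C/Q$. It therefore equals $1$.
\end{proof}

\subsection{Skewed coefficients and larger random sets}
We leave two questions open. The first is whether the frontier case of Theorem~\ref{thm:main} holds when the third moments do not vanish. The third cumulant would bring in the number of additive triples in the explored set, divided by $N$. For a random-like set of $N^{2/3}$ points this ratio is of order one, so the frontier appears to be exactly critical.

The second concerns path-dependent sets of dimension above $3/4$, such as the pioneer times, at which the curve lies on the frontier of its own past. Theorem~\ref{thm:sing} suggests that the corresponding laws are singular, but it applies only to fixed sets.

\appendix
\section{Stable disconnection by Brownian paths}\label{app}

Let $W^1,W^2$ be independent planar Brownian motions, started uniformly on the unit circle and stopped on reaching radius $R$. We use the two-path disconnection exponent \cite{Law96,LSW02} in the standard form
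\begin{equation}\label{eq:LSW}
\P(W^1\cup W^2\text{ does not separate $0$ from }\infty)=R^{-2/3+o(1)},\qquad R\to\infty.
\end{equation}
Say that a pair of paths \emph{$\sigma$-surrounds} $0$ if every pair at uniform distance less than $\sigma$ from it avoids $0$ and separates $0$ from $\infty$. The next lemma is close to the absence of ``touchings'' shown in \cite{BCL16}. We include a proof.

\begin{lemma}\label{lem:stable}
Almost surely, if $W^1\cup W^2$ separates $0$ from $\infty$, then the pair $\sigma$-surrounds $0$ for some $\sigma>0$.
\end{lemma}

\begin{proof}
A \emph{piece} is the restriction of one of the stopped paths to the part of an interval $[j/K,(j+1)/K]$ within its lifetime, where $j,K$ are integers. We claim that, almost surely, any two pieces with the same $K$ that meet continue to meet under all small perturbations.

This is clear for consecutive pieces of one path. Otherwise condition on the first piece, taken to be the earlier one if both belong to the same path. Let $t_*$ be the first time at which the second piece hits it. Almost surely $t_*$ is not the final time of the second piece, because the first piece has zero area and meets the circle of radius $R$ in at most one point.

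Fix a smooth curve that winds once around the origin and crosses itself transversally. By the strong Markov property, scaling, the support theorem and Blumenthal's law, the second piece closely follows arbitrarily small copies of this curve, centered at the hitting point, just after $t_*$. Such a loop still surrounds a neighborhood of the hitting point after a small perturbation. The first piece joins the inside of the loop to its outside, and so do its small perturbations. This proves the claim.

The paths almost surely stay at a distance $d>0$ from $0$. Choose $K$ so that all pieces have diameter less than $d/10$. Around a point of each piece take the disc of radius $d/3$, and choose a branch of the argument on it. When two pieces meet, their branches differ by a constant in $2\pi\Z$ on the intersection of their discs.

If the union separates $0$ from $\infty$, then by Borsuk's criterion it carries no continuous branch of the argument. So these constants have a nonzero sum along some cycle of successively meeting pieces. After a small perturbation, those pieces remain in their discs and still meet. Their union then contains a closed curve with nonzero winding number around $0$.
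\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:BM}]
We use the usual submultiplicativity argument for these exponents. Fix $\beta<\beta'<2/3$. By \eqref{eq:LSW} and Lemma~\ref{lem:stable}, we can choose first $R$ and then $\sigma>0$ so that $(W^1,W^2)$ fails to $\sigma$-surround $0$ with probability at most $(2R)^{-\beta'}/9$.

Given a small $s>0$, put $R_j=(2s/\sigma)(2R)^j$ for $j\ge0$. For each half of $W$, take the subpath from its first visit to radius $R_j$ to its first visit to radius $RR_j$. Condition on both halves up to their first visits to radius $R_j/2$. By the Poisson kernel formula, each subpath starts with density at most $3$ with respect to the uniform law. So the conditional probability that the $j$th pair fails to $\sigma R_j$-surround $0$ is at most $(2R)^{-\beta'}$. All earlier pairs are measurable under this conditioning.

If $\dist(W|_{[-1,1]},\cC)\le s$, some $\omega\in\cC$ is at distance less than $2s\le\sigma R_j$ from $W$. No two subpaths of $\omega$ can avoid $0$ and separate it from $\infty$. Hence every pair that is completed within time $1$ fails.

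Let $\upsilon=1-\beta/\beta'$. Both halves reach radius $s^\upsilon$ within time $1$, except with probability $Ce^{-cs^{-2\upsilon}}$. Multiplying the conditional bounds over all $j$ with $RR_j\le s^\upsilon$ gives $Cs^{(1-\upsilon)\beta'}=Cs^\beta$.
\end{proof}

\end{document}
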